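\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Existence and mass gap for the massless Liouville model in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
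\maketitle

\begin{abstract}
Let $X$ be the two-dimensional Gaussian Free Field with average zero on a convex domain or a rectangular torus of area $L^2$, and let $M_L$ be the total mass of its multiplicative chaos with parameter $\beta\in(0,8\pi)$. We prove that for every $\lambda>0$ the law of $X$ tilted by $e^{-\lambda M_L}$ converges as $L\to\infty$. The limit does not depend on the shape of the volume. It is non-Gaussian, satisfies the Osterwalder--Schrader axioms and has a mass gap. This constructs the massless Liouville field theory in the plane in the whole subcritical regime, and proves a strong form of a conjecture of Hofstetter and Zeitouni.

As an application we determine the lower tail of the multiplicative chaos up to a factor $1+o(1)$. On the torus of area $1$ and aspect ratio $y$, as $r\to0$,
\[
\P(M_1\le r)\sim 2\sqrt{y}\,\eta(iy)^2\exp\big(-c_*r^{-8\pi/\beta}\big),
\]
where $\eta$ is Dedekind's function and $c_*>0$ depends only on $\beta$.
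\end{abstract}

\section{Introduction}

\subsection{Model and main results}

This paper concerns the massless Gaussian Free Field in two dimensions with its average removed, tilted by the negative exponential of its multiplicative chaos, in the limit of large volume. Throughout, $\beta\in(0,8\pi)$ is fixed and
\begin{equation}
\gamma=\sqrt\beta,\qquad \kappa=\frac{8\pi}{\beta},\qquad \alpha=\frac{\kappa}{\kappa+1}.
\end{equation}
A \emph{shape} $\Lambda_1$ is either a bounded open convex subset of $\R^2$ of area $1$ containing the origin, or a torus $\R^2/(y^{-1/2}\Z\times y^{1/2}\Z)$ with aspect ratio $y>0$. We set $\Lambda_L=L\Lambda_1$. Let $X$ be the Gaussian Free Field with covariance $(-\Delta)^{-1}$, on the whole plane in the first case and on $\Lambda_L$ in the second, with the additive constant fixed by $\int_{\Lambda_L}X=0$. With $X_r$ denoting circle averages, the total mass of the multiplicative chaos is
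\begin{equation}
M_L=\lim_{r\to0}\int_{\Lambda_L}r^{\beta/4\pi}e^{\gamma X_r(x)}\,dx .
\end{equation}
The limit is non-trivial precisely for $\beta<8\pi$. The massless Liouville model in $\Lambda_L$ with coupling constant $\lambda>0$ is the probability measure
\begin{equation}\label{eq:nu}
\nu_{L,\lambda}(dX)=\frac{e^{-\lambda M_L}\,\P(dX)}{\E[e^{-\lambda M_L}]} .
\end{equation}
It was proposed by Hofstetter and Zeitouni \cite[Section 2]{HZ}, who studied its hierarchical version and left open both tightness and decay of correlations for \eqref{eq:nu} as $L\to\infty$.

A \emph{cylinder function} is a function $F=F_0(X(f_1),\dots,X(f_k))$, where $f_i\in C_c^\infty(\R^2)$ and $F_0\in C^1(\R^k)$ has polynomially bounded gradient. We write $DF=\sum_i(\partial_iF_0)f_i$ and $\supp F=\bigcup_i\supp f_i$. The $L^2$ norm is denoted by $\|\cdot\|$ and expectation under $\nu$ by $\avg{\cdot}_\nu$. Our main result is the following.

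\begin{theorem}\label{thm:main}
For every $\beta\in(0,8\pi)$ and $\lambda>0$ there is a probability measure $\nu_\lambda$ on $S'(\R^2)$ with the following properties.
\begin{enumerate}
\item[(i)] For every shape and all $f_1,\dots,f_k\in C_c^\infty(\R^2)$, the law and all moments of $(X(f_1),\dots,X(f_k))$ under $\nu_{L,\lambda}$ converge as $L\to\infty$ to those under $\nu_\lambda$.
\item[(ii)] There is $m_\beta>0$ such that, with $m=m_\beta\lambda^{\alpha/2}$, all cylinder functions $F,G$ satisfy
\begin{equation}\label{eq:main}
|\cov_{\nu_\lambda}(F,G)|\le m^{-2}e^{-m\dist(\supp F,\,\supp G)}\avg{\|DF\|^2}_{\nu_\lambda}^{1/2}\avg{\|DG\|^2}_{\nu_\lambda}^{1/2}.
\end{equation}
\item[(iii)] The measure $\nu_\lambda$ is centred and not Gaussian. Its moments satisfy the Osterwalder--Schrader axioms. The associated Hamiltonian has a unique vacuum and no spectrum in $(0,m)$.
\end{enumerate}
\end{theorem}

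With the notation $f_x=f(\cdot-x)$ we obtain the following consequence.

\begin{corollary}\label{cor:conj}
For every shape, $\lambda>0$ and $f,g\in C_c^\infty(\R^2)$ there is $C$ such that for all $x\in\R^2$ and $r>0$,
\begin{equation}
\limsup_{L\to\infty}\ \sup_{x'\colon|x-x'|=r}\big|\avg{X(f_x)X(g_{x'})}_{\nu_{L,\lambda}}\big|\le Ce^{-mr}.
\end{equation}
\end{corollary}

The conjecture at the end of \cite[Section 2]{HZ} is that, for a square, the left hand side tends to $0$ as $r\to\infty$ once the expectation is restricted to suitable events of high probability. Corollary \ref{cor:conj} needs no such events and gives an exponential rate. The conjecture is formulated with a lattice spacing and a mass, which are sent to zero before $L\to\infty$. These two limits produce \eqref{eq:nu}, up to a constant factor in $\lambda$. The square is written as $[0,L)^2$ in \cite{HZ}, with a footnote allowing squares that exhaust the plane. We use the latter choice, and make no claim about points at bounded distance from the boundary.

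Our second result concerns the denominator in \eqref{eq:nu}, and with it the lower tail of $M=M_1$. Let $\eta(iy)=e^{-\pi y/12}\prod_{k\ge1}(1-e^{-2\pi ky})$.

\begin{theorem}\label{thm:tail}
There is $C_*\in(0,\infty)$, depending only on $\beta$, such that the following holds with $\sigma=\alpha C_*$ and $c_*=\sigma^{\kappa+1}/\kappa$.
\begin{enumerate}
\item[(i)] For every shape, as $t\to\infty$ and $r\to0$,
\begin{equation}\label{eq:first-order}
-\log\E[e^{-tM}]\sim C_*t^\alpha,\qquad -\log\P(M\le r)\sim c_*r^{-\kappa}.
\end{equation}
\item[(ii)] For the torus of aspect ratio $y$ there is $c>0$ such that, as $s,t\to\infty$ and $r\to0$,
\begin{align}
\Gamma(s)\,\E[M^{-s}]&=\sqrt{2\pi\beta y}\;\eta(iy)^2\Big(\frac{s}{e\sigma}\Big)^{s/\alpha}\big(1+O(e^{-c\sqrt s})\big),\label{eq:moments}\\
\E[e^{-tM}]&\sim\alpha\sqrt{\beta C_*y}\;\eta(iy)^2\,t^{\alpha/2}e^{-C_*t^\alpha},\label{eq:laplace}\\
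\P(M\le r)&\sim2\sqrt y\;\eta(iy)^2\,e^{-c_*r^{-\kappa}}.\label{eq:small-ball}
\end{align}
\end{enumerate}
\end{theorem}

The prefactor in \eqref{eq:small-ball} does not depend on $\beta$. It is twice the square root of the zeta-regularised determinant of the Laplacian. We do not compute the constants $C_*$ and $m_\beta$.

\subsection{Additional results}

The constant $C_*$ also determines the susceptibility of $\nu_\lambda$. Moreover, in spite of the mass gap, $\nu_\lambda$ does not concentrate like a massive Gaussian field.

\begin{proposition}\label{prop:additional}
Let $\lambda>0$.
\begin{enumerate}
\item[(i)] If $f\in C_c^\infty(\R^2)$ and $\int f=1$, then $\int_{\R^2}\avg{X(f)X(f_x)}_{\nu_\lambda}dx=(\alpha^2\beta C_*\lambda^\alpha)^{-1}$.
\item[(ii)] There is no constant $C$ such that $\avg{e^{X(f)}}_{\nu_\lambda}\le e^{C\|f\|^2}$ for all $f\in C_c^\infty(\R^2)$.
\end{enumerate}
\end{proposition}

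Thus $\nu_\lambda$ satisfies a Poincar\'e inequality, which is \eqref{eq:main} with $F=G$, but by Herbst's argument it satisfies no log-Sobolev inequality for the gradient $D$.

\subsection{The zero mode and an outline of the proof}\label{sec:zero-mode}

Scale invariance of the Gaussian Free Field gives
\begin{equation}\label{eq:scaling}
(X(L\,\cdot),M_L)\stackrel{d}{=}(X,L^{2/\alpha}M),
\end{equation}
where the field on the right is the one for $\Lambda_1$. In particular, under $\nu_{L,\lambda}$ the law of $X(L\,\cdot)$ depends only on $\lambda L^{2/\alpha}$.

We replace the constraint on the average by a Lagrange multiplier $\rho>0$. Let $\mu_L$ be the law of $\phi=X+\bar\phi$ when $(X,\bar\phi)$ has distribution proportional to
\begin{equation}\label{eq:mu}
\exp\big(\rho|\Lambda_L|\bar\phi-e^{\gamma\bar\phi}M_L\big)\,\P(dX)\,d\bar\phi .
\end{equation}
This measure is finite because $M_L$ has all negative moments. Set
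\begin{equation}
s=\rho|\Lambda_L|/\gamma,\qquad N=e^{\gamma\bar\phi}M_L .
\end{equation}
Changing variables from $\bar\phi$ to $N$ shows the first of the following two properties of $\mu_L$, and the second is immediate.
\begin{enumerate}
\item[(Z1)] $N$ has the Gamma distribution with parameter $s$ and is independent of $X$. The law of $X$ is proportional to $M_L^{-s}\,\P(dX)$.
\item[(Z2)] Given $\bar\phi$, the law of $X$ is $\nu_{L,\lambda}$ with $\lambda=e^{\gamma\bar\phi}$.
\end{enumerate}

The measure $\mu_L$ has the local potential ${:}e^{\gamma\phi}{:}-\rho\phi$. Its second derivative is a singular random measure, which becomes arbitrarily small where $\phi$ is very negative. So there is no convexity estimate in a box that holds uniformly in the boundary condition, and one has to show that the drift $\rho$ prevents such regions from persisting. We do this with the Langevin dynamics. After subtracting a Gaussian field $Z$, the remainder $v=\phi-Z$ solves
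\[
\partial_tv=\Delta v+\rho-\gamma\,{:}e^{\gamma Z}{:}\,e^{\gamma v}+\text{smooth noise}.
\]
The function $e^{-\gamma v}$ then satisfies a \emph{linear} differential inequality in which $\gamma\rho$ acts as a squared mass and the chaos is only a source term. This inequality survives the addition of any drift that is small in $L^2$, and this stability yields a spectral gap uniform in the volume (Section \ref{sec:gap}). In Section \ref{sec:limit} we compare different volumes by a coupling and return from $\mu_L$ to $\nu_{L,\lambda}$. Theorem \ref{thm:tail} is proved in Section \ref{sec:tail}.

\subsection{Notation}

Constants $c,C>0$ may change from line to line. They may depend on $\beta$ and, except in Section \ref{sec:gap}, on the shapes under consideration. They never depend on the volume or the lattice spacing. We always take $L$ large enough. We write $a\sim b$ if $a/b\to1$, $\sd$ for the standard deviation, and $S_R=[-R,R]^2$.

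\section{Relation to a lattice model and its dynamics}\label{sec:lattice}

All estimates are proved in finite dimensions, uniformly in the regularisation. Here we introduce the regularisation and list the standard results that we use.

Let $\epsilon=2^{-n}\le1/8$ and $\T=\epsilon\Z^2/(L_1\Z\times L_2\Z)$, where $L_1,L_2\ge10$ are even multiples of $\epsilon$. Integrals over subsets of $\T$ are sums with weight $\epsilon^2$, and $(f,g)=\int fg$, $\phi(f)=(\phi,f)$, $|\Lambda|=\int_\Lambda1$. We set
\[
\Delta f(x)=\epsilon^{-2}\sum_{x'\sim x}(f(x')-f(x)),\qquad \|\nabla f\|^2=(f,-\Delta f)=\sum_{\text{edges }\{x,x'\}}(f(x)-f(x'))^2,
\]
and $\|f\|_{H^1}^2=\|f\|^2+\|\nabla f\|^2$. A subscript $Q$ restricts these norms to the vertices and edges inside $Q$. A square of side $r$ consists of $r/\epsilon\times r/\epsilon$ vertices. For non-empty $\Lambda\subseteq\T$ let
\begin{equation}\label{eq:H}
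V[\phi]=a_\beta\,\epsilon^{\beta/4\pi}e^{\gamma\phi},\qquad H(\phi)=\frac12\|\nabla\phi\|^2+\int_\Lambda(V[\phi]-\rho\phi),\qquad\mu(d\phi)\propto e^{-H(\phi)}d\phi,
\end{equation}
with $a_\beta>0$ as in Lemma \ref{lem:approx} below. Unless indicated otherwise, $\avg{\cdot}$ and $\cov$ refer to $\mu$. Let $\bar\phi$ be the average of $\phi$ on $\Lambda$, $X=\phi-\bar\phi$ and $M_L=\int_\Lambda V[X]$. Then (Z1) and (Z2) hold on the lattice, with $\P$ the law of the discrete Gaussian Free Field on $\T$ with average zero on $\Lambda$.

If $\Lambda_L$ is a torus, we round its side lengths and take $\Lambda=\T$. If $\Lambda_L$ is planar, we take $\Lambda=\Lambda_L\cap\epsilon\Z^2$ inside a square torus $\T$ of side $\ell\ge L^2$. The \emph{continuum limit} means $\epsilon\to0$ at fixed $L$, preceded in the planar case by $\ell\to\infty$.

\paragraph{Heat kernel estimates.}
Let $P_t=e^{t\Delta}$, with kernel $p_t$, and let $Y$ be the random walk with generator $\Delta$. The following bounds are consequences of the usual local limit and large deviation estimates for simple random walk \cite{LL}. Uniformly in $\epsilon$ and $\T$,
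\begin{gather}
\int_0^1p_t(x,x')\,dt=\frac1{2\pi}\log_+\frac1{|x-x'|\vee\epsilon}+O(1),\qquad p_t(x,x')\le C\ \text{ if }t\vee|x-x'|\ge1,\label{eq:heat}\\
p_t(x,x')\ge c_r>0\ \text{ if }t\in[\tfrac12,1],\ |x-x'|\le r,\qquad \P\Big(\sup_{t\le R}|Y_t-Y_0|\ge R/4\Big)\le Ce^{-cR}.\label{eq:heat2}
\end{gather}
In the discretisation of $\Lambda_L$ the free field satisfies, for $x,x'\in\Lambda$,
\begin{equation}\label{eq:green}
\E[X(x)X(x')]=\frac1{2\pi}\log\frac{L}{|x-x'|\vee\epsilon}+O(1),\qquad\E[(P_1X(x))^2]\le C\log L .
\end{equation}
We also use the mean value inequality, which follows by testing against a smoothly truncated heat kernel: if $R\ge2$, $w\ge0$ and $\partial_tw\le\Delta w$ on $[-2R^2,0]\times S_{2R}$, then
\begin{equation}\label{eq:mean-value}
\sup_{[-R^2,0]\times S_R}w\le CR^{-4}\int_{-2R^2}^0\int_{S_{2R}}w .
\end{equation}

\begin{lemma}\label{lem:approx}
There is $a_\beta>0$, independent of the shape, such that $(X(f_1),\dots,X(f_k),M_L)$ converges in law under $\P$ to its continuum counterpart, and all negative moments of $M_L$ stay bounded in the continuum limit.
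\end{lemma}

\begin{proof}
This is standard. The limit $\ell\to\infty$ is a limit of Gaussian vectors of fixed dimension, along which $M_L\ge a_\beta\epsilon^{\beta/4\pi}|\Lambda|$. As $\epsilon\to0$, the asymptotics of the potential kernel \cite{LL} show that the covariances converge off the diagonal, and that $\var X(x)$ minus the variance of the circle average of radius $\epsilon$ tends to a universal constant. This constant determines $a_\beta$. By \eqref{eq:green} the lattice covariance exceeds the continuum one by at most a constant. Hence Kahane's convexity inequality \cite{Ka} bounds the negative moments, and a moment of order larger than $1$, by multiples of the continuum ones, which are finite \cite[Chapter 3]{BP}. Finally, realise all fields in Fourier space from one white noise. Convergence of the fields, convergence in measure of the covariances and uniform integrability of the total masses imply convergence of the chaos in $L^1$, by Shamov's theorem \cite{Sh}.
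\end{proof}

By (Z1), the lemma implies that $\E[M_L^{-s}]$ converges in the continuum limit, and so do the laws and moments of $(\phi(f),\bar\phi)$ under $\mu$ and of $X(f)$ under $\nu_{L,\lambda}$.

\paragraph{Convexity and monotonicity.}
Suppose that a Gaussian measure is tilted by a log-concave function, and that $U$ is linear with Gaussian variance $\tau^2$. By the Brascamp--Lieb inequality \cite{BL}, under the tilted measure $U$ has variance at most $\tau^2$ and $\avg{e^{U-\avg U}}\le e^{\tau^2/2}$. Since $\log M_L$ is convex in $X$, this applies to the laws of $X$ in both (Z1) and (Z2).

By Pr\'ekopa's theorem, $\phi(f)$, $\bar\phi$ and $X(f)$ have log-concave laws under all our measures. We use three facts on log-concave laws on $\R$; see \cite[Section 5]{LV} and \cite{CS}.
\begin{enumerate}
\item[(L1)] The $L^k$ norm is at most $Ck$ times the $L^2$ norm.
\item[(L2)] Weak convergence implies convergence of all moments. If the limit is a standard Gaussian, it also implies pointwise convergence of the densities.
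\item[(L3)] The density at the mean lies between $c/\sd$ and $C/\sd$.
\end{enumerate}
Since $\partial^2H/\partial\phi(x)\partial\phi(x')\le0$ for $x\ne x'$, the measure $\mu$ satisfies the FKG inequality. As observed by Newman \cite{Ne}, it follows that
\begin{equation}\label{eq:newman}
|\cov(F,G)|\le\cov(\tilde F,\tilde G)\qquad\text{if $\tilde F\pm F$ and $\tilde G\pm G$ are increasing.}
\end{equation}

\paragraph{The dynamics.}
Let $D_x=\epsilon^{-2}\partial/\partial\phi(x)$, and let $B_t(x)$ be independent Brownian motions of variance $\epsilon^{-2}t$. The diffusion
\begin{equation}\label{eq:sde}
d\phi_t=\big(\Delta\phi_t+\one_\Lambda(\rho-\gamma V[\phi_t])\big)dt+\sqrt2\,dB_t
\end{equation}
is non-explosive, ergodic and reversible for $\mu$, with Dirichlet form $\avg{\|DF\|^2}$. A stationary solution indexed by $t\in\R$ determines the increments of $B$. It is therefore jointly stationary with
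\[
Z_t=\sqrt2\int_{-\infty}^tP_{t-r}(1-P_1)\,dB_r .
\]
The Gaussian field $Z=Z_0$ has covariance $\int_0^1P_t\,dt-\int_1^2P_t\,dt$, so that by \eqref{eq:heat}
\begin{equation}\label{eq:Z}
\E[Z(x)Z(x')]=\frac1{2\pi}\log_+\frac1{|x-x'|\vee\epsilon}+O(1),\qquad c\le\E V[Z](x)\le C .
\end{equation}
The remainder $v_t=\phi_t-Z_t$ satisfies
\begin{equation}\label{eq:v}
dv_t=\big(\Delta v_t+\one_\Lambda(\rho-\gamma V[Z_t]e^{\gamma v_t})\big)dt+\sqrt2\,P_1dB_t .
\end{equation}
The quadratic variation of $v_t(x)$ grows at rate $2\bar p$, where $\bar p=p_2(x,x)\le C$. From now on we fix $\rho$, depending only on $\beta$, such that for all $\epsilon$ and $\T$
\begin{equation}\label{eq:rho}
\gamma\rho\ge10+\beta\bar p .
\end{equation}
Thanks to \eqref{eq:scaling}, this one value of $\rho$ will cover all $\lambda>0$.

\section{Literature}

The closest earlier work is \cite{HZ}. For the balanced Branching Random Walk it establishes the first order asymptotics of the negative exponential moments along geometric sequences and, for particular coupling constants, a decay of correlations without a rate on events of high probability.

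With a mass term in the reference measure, the exponential interaction is well understood. The infinite volume limit and the mass gap go back to Albeverio and H{\o}egh-Krohn \cite{AH}, and Gubinelli, Hofmanov\'a and Rana \cite{GHR} proved exponential decay by stochastic quantisation. In these works the decay comes from the mass term.

Without a mass term, recent progress concerns the sinh-Gordon model. Guillarmou, Gunaratnam and Vargas \cite{GGV} constructed it on the cylinder. Abdelghani, Bauerschmidt, Hofstetter and Zeitouni \cite{ABHZ} proved a mass gap for its hierarchical version. Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} constructed the model in the plane, with a mass gap, for $\beta<4\pi$. Their proof establishes a log-Sobolev inequality by means of correlation inequalities for even potentials. Our potential is not even, and by Proposition \ref{prop:additional} the log-Sobolev inequality is false for it.

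Small deviations of the chaos of a field with zero average were studied by Lacoin, Rhodes and Vargas \cite{LRV}. Barashkov, Oikarinen and Wong \cite{BOW} proved $c_1r^{-\kappa}\le-\log\P(M\le r)\le c_2r^{-\kappa}$ for a class of log-correlated fields on the torus. They also pointed out the interest of extending the results of \cite{HZ} to the Gaussian Free Field. On the circle the law of the total mass is given by the Fyodorov--Bouchaud formula, proved by Remy \cite{Re}, and \eqref{eq:small-ball} is an asymptotic two-dimensional counterpart. Positive integer moments of $M$ are partition functions of a logarithmic gas with a neutralising background. The determinant in \eqref{eq:moments} is analogous to the finite size corrections predicted for Coulomb gases in \cite{JMP,ZW}.

Several of our tools are borrowed. The integration of the zero mode in (Z1) is familiar from Liouville conformal field theory \cite{DKRV}. The splitting $\phi=Z+v$ is that of Da Prato and Debussche \cite{DPD}; see \cite{HKK} for the exponential interaction. The random walk representation of covariances is due to Helffer and Sj\"ostrand \cite{HS} and was developed in \cite{NS,DGI}. Lyapunov functions are a classical route to Poincar\'e inequalities \cite{BBCG}, and exponential weights turn a gap into spatial decay as in \cite{CT}. Coupling two Langevin dynamics through their noise is the method of Funaki and Spohn \cite{FS}; see also \cite{GHR}. The main new ingredient is Proposition \ref{prop:gap}.

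\section{Decay of correlations on the torus}\label{sec:gap}

In this section all constants depend only on $\beta$. In particular they are uniform in $\epsilon$ and in $L_1,L_2\ge10$.

\subsection{A Poincar\'e inequality for the multiplicative chaos}

We first show that with positive probability the chaos of $Z$ is spread out enough to act as a mass on $H^1$ functions. This is the step that requires $\beta<8\pi$.

\begin{lemma}\label{lem:chaos}
There are $p_*>0$ and $C$ such that for every square $Q\subset\T$ of side $1$, with probability at least $p_*$ the following holds for all $g,v\colon Q\to\R$:
\begin{equation}\label{eq:chaos}
\|g\|_Q^2\le C\|\nabla g\|_Q^2+C\|e^{-\gamma v/2}\|_{H^1(Q)}^2\int_Qg^2\,V[Z+v].
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta=\beta/2\pi<4$, and choose $q\in(0,1)$ such that $2\delta:=2-\theta(1+q)/2>0$. Write $V(S)=\int_SV[Z]$. Let $S$ be a square of side $2^{-j}$ with $0\le j\le n$, and let $Z_S$ be the average of $Z$ on $S$. By \eqref{eq:Z}, both $\var Z_S$ and $\E[Z(x)Z_S]$, $x\in S$, equal $\frac{j\log2}{2\pi}+O(1)$. H\"older's inequality and a Gaussian computation give
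\begin{equation}\label{eq:fractional}
\E[V(S)^q]\le\E\big[V(S)e^{-\gamma(1-q)Z_S}\big]^q\,\E\big[e^{\gamma qZ_S}\big]^{1-q}\le C2^{-jq(2+\theta(1-q)/2)} .
\end{equation}

For $x\in Q$ let $Q_j(x)$ be the dyadic subsquare of $Q$ of side $2^{-j}$ containing $x$, and let $\P^x$ be the law of $Z$ tilted by $V[Z](x)$. By the Cameron--Martin formula and \eqref{eq:Z}, the tilt amounts to multiplying $V[Z](x')$, $x'\in Q$, by a deterministic factor of size at most $C(|x-x'|\vee\epsilon)^{-\theta}$. We split $Q_j(x)$ into dyadic annuli around $x$, and use \eqref{eq:fractional} and the subadditivity of $t\mapsto t^q$ to get
\[
\E^x[V(Q_j(x))^q]\le C\sum_{i=j}^n2^{iq\theta}2^{-iq(2+\theta(1-q)/2)}\le C2^{-2jq\delta}.
\]
Call $x$ good if $V(Q_j(x))\le T2^{-j\delta}$ for all $0\le j\le n$. By Markov's inequality we can fix $T$ such that $\P^x(x\text{ is good})\ge1/2$. Let $V'$ be the restriction of the measure $V$ to the good points. Then $\E V'(Q)\ge c_1>0$, and $V'(S)\le T2^{-j\delta}$ for every dyadic square $S\subseteq Q$ of side $2^{-j}$. In particular $V'(Q)\le T$, so the event $V'(Q)\ge c_1/2$ has probability at least $p_*=c_1/(2T)$.

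On this event let $\pi=V'/V'(Q)$. This is a probability measure with density at most $CV[Z]$. Let $g_j(x)$ be the average of $g$ on $Q_j(x)$, so that $g_n=g$ and $g_0$ is constant. The Poincar\'e inequality on a square gives $|g_{j+1}(x)-g_j(x)|^2\le C\|\nabla g\|_{Q_j(x)}^2$. Hence $\|g_{j+1}-g_j\|_{L^2(\pi)}^2\le C2^{-j\delta}\|\nabla g\|_Q^2$, and summing over $j$ yields $\|g-g_0\|_{L^2(\pi)}\le C\|\nabla g\|_Q$. Consequently, for all $g$,
\begin{equation}\label{eq:trace}
\|g\|_Q\le C\|\nabla g\|_Q+\int|g|\,d\pi,\qquad\|g\|_{L^2(\pi)}\le C\|g\|_{H^1(Q)} .
\end{equation}
Finally, $(\int|g|\,d\pi)^2\le\int e^{-\gamma v}d\pi\int g^2e^{\gamma v}d\pi$. We insert this into the first inequality of \eqref{eq:trace} and apply the second to $e^{-\gamma v/2}$. This proves \eqref{eq:chaos}.
\end{proof}

\subsection{The spectral gap}

For the rest of this section $\Lambda=\T$. We need two elementary inequalities. Let $\omega>0$ be such that $\log\omega$ is $a$-Lipschitz with $a\le1$. Then $(\omega(x)-\omega(x'))^2\le2a^2\epsilon^2\omega(x)\omega(x')$ on every edge, so for all $\psi$
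\begin{equation}\label{eq:weight}
(\omega^2\psi,-\Delta\psi)=\|\nabla(\omega\psi)\|^2-\sum_{\{x,x'\}}(\omega(x)-\omega(x'))^2\psi(x)\psi(x')\ge\|\nabla(\omega\psi)\|^2-4a^2\|\omega\psi\|^2 .
\end{equation}
The second is Ladyzhenskaya's inequality, which passes to the lattice by bilinear interpolation:
\begin{equation}\label{eq:lady}
\|g\|_{L^4}^2\le C\|g\|\,\|g\|_{H^1}.
\end{equation}

The Hessian of $H$ is $-\Delta+\beta V[\phi]$. For a square $Q$ of side $1$ we measure its local strength by
\[
k_Q(\phi)=1\wedge\min\Big\{\|\nabla g\|_Q^2+\beta\int_Qg^2V[\phi]\colon\|g\|_Q=1\Big\}.
\]
This function has no positive lower bound. The next result says that concentrating on the set where it is small costs a definite amount of Dirichlet energy.

\begin{proposition}\label{prop:gap}
There is $c_0\in(0,1]$ such that for all $Q$ and all $F\in C_c^\infty(\R^\T)$,
\begin{equation}\label{eq:gap}
\avg{\|DF\|^2}+\avg{k_QF^2}\ge c_0\avg{F^2}.
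\end{equation}
\end{proposition}

\begin{proof}
Replacing $F$ by $(F^2+\delta)^{1/2}$ and letting $\delta\to0$ at the end, we may assume that $F$ is smooth, positive and constant outside a compact set. We normalise $\avg{F^2}=1$. Let $(\phi_t)_{t\in\R}$ be the stationary solution of \eqref{eq:sde} with the additional bounded drift $h=2DF/F$. Its law at a fixed time is $F^2\mu$, and
\[
I:=\E\|h(\phi_0)\|^2=4\avg{\|DF\|^2}.
\]
Define $Z_t$ from the driving noise as before and let $v_t=\phi_t-Z_t$. The pair $(Z_t,v_t)$ is stationary, the law of $Z_t$ does not depend on $F$, and $v_t$ solves \eqref{eq:v} with the additional drift $h$.

Let $\psi=e^{-\gamma v/2}$. By It\^o's formula,
\[
d(\psi^2)=\big[\psi^2(-\gamma\Delta v-\gamma\rho-\gamma h+\beta\bar p)+\beta V[Z]\big]dt-\sqrt2\,\gamma\psi^2\,P_1dB .
\]
Set $\omega=e^{-\dist(\cdot,Q)}$, $g=\omega\psi$ and $W=\|g\|^2$. Since $\log t\le t-1$, we have $-\gamma\Delta v=2\Delta\log\psi\le2\psi^{-1}\Delta\psi$. So \eqref{eq:weight} gives
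\[
\int\omega^2\psi^2(-\gamma\Delta v)\le-2\|\nabla g\|^2+8W,
\]
and \eqref{eq:lady} gives
\[
\gamma\int|h|g^2\le C\|h\|\,\|g\|\,\|g\|_{H^1}\le\|g\|_{H^1}^2+C\|h\|^2W .
\]
By the choice \eqref{eq:rho} of $\rho$, the drift of $W$ is therefore at most
\[
-\|g\|_{H^1}^2+C\|h\|^2W+\beta\int\omega^2V[Z].
\]
For $A\ge1$ we apply It\^o's formula to $\log(A+W)$. This process is stationary and integrable. Its martingale part has quadratic variation at most $2\beta\bar p$ per unit time, and the second order term is non-positive. Taking expectations and using \eqref{eq:Z} and $\int\omega^2\le C$, we obtain
\[
\E\Big[\frac{\|g\|_{H^1}^2}{A+W}\Big]\le C\Big(I+\frac1A\Big).
\]
If $\|g\|_{H^1}^2>A$, the fraction is at least $1/2$. Hence we can fix $A$ large and $I_0>0$ small, depending only on $\beta$, such that $I\le I_0$ implies $\P(\|g\|_{H^1}^2>A)\le p_*/2$.

Suppose that $I\le I_0$. Then with probability at least $p_*/2$ we have both \eqref{eq:chaos} and $\|\psi\|_{H^1(Q)}^2\le C\|g\|_{H^1}^2\le CA$. On this event $k_Q(\phi_0)\ge c$, and so $\avg{k_QF^2}=\E k_Q(\phi_0)\ge cp_*/2$. If instead $I>I_0$, then $\avg{\|DF\|^2}>I_0/4$. In both cases \eqref{eq:gap} follows.
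\end{proof}

\subsection{Exponential decay}

Let $m_0=\sqrt{c_0/8}$. We write $\mathsf E_x$ for expectation over the random walk $Y$ started at $x$, taken independent of everything else.

\begin{proposition}\label{prop:decay}
Let $F,G\in C^1(\R^\T)$ have polynomially bounded gradients and depend on the field in two sets at distance $d\ge0$. Then
\begin{equation}\label{eq:decay}
|\cov(F,G)|\le m_0^{-2}e^{-m_0d}\avg{\|DF\|^2}^{1/2}\avg{\|DG\|^2}^{1/2}.
\end{equation}
Moreover, the stationary solution of \eqref{eq:sde} satisfies, for all $x\in\T$ and $t\ge0$,
\begin{equation}\label{eq:survival}
\E\,\mathsf E_x\Big[\exp\Big(-\beta\int_0^tV[\phi_{-r}](Y_r)\,dr\Big)\Big]\le e^{-c_0t}.
\end{equation}
\end{proposition}

\begin{proof}
For functions $U=U(x,\phi)$ define
\[
T_tU(x,\phi)=\E\big[\mathsf E_x[e^{-\beta\int_0^tV[\phi_r](Y_r)dr}\,U(Y_t,\phi_t)]\bigm|\phi_0=\phi\big].
\]
This is a symmetric semigroup on $L^2(dx\otimes\mu)$. Its form is the closure, from smooth compactly supported functions, of
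\[
\cE(U,U)=\int\avg{\|DU(x,\cdot)\|^2}\,dx+\Big\langle\|\nabla U\|^2+\beta\int V[\phi]U^2\Big\rangle .
\]
We integrate over all lattice translates $Q+z$ of $Q$. Each vertex is then counted with total weight $1$ and each edge with total weight at most $1$. Hence Proposition \ref{prop:gap} gives
\begin{equation}\label{eq:witten}
\cE(U,U)\ge\int dx\int_{z\colon x\in Q+z}dz\,\big\langle\|DU(x,\cdot)\|^2+k_{Q+z}U(x,\cdot)^2\big\rangle\ge c_0\avg{\|U\|^2}.
\end{equation}
By reversibility and translation invariance, the left hand side of \eqref{eq:survival} equals $|\T|^{-1}\avg{(1,T_t1)}$. This is at most $e^{-c_0t}$ by \eqref{eq:witten}.

For \eqref{eq:decay} we may assume by approximation that $F$ and $G$ are smooth with bounded derivatives. Differentiating \eqref{eq:sde} in the initial condition shows that the gradient of $\E[G(\phi_t)\mid\phi_0=\phi]$ is $U_t=T_tDG$. This yields the Helffer--Sj\"ostrand formula
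\begin{equation}\label{eq:HS}
\cov(F,G)=\int_0^\infty\avg{(DF,U_t)}\,dt .
\end{equation}
Let $\log\omega$ be $m_0$ times the distance to the set on which $G$ depends. By \eqref{eq:weight} and \eqref{eq:witten},
\[
\frac12\frac{d}{dt}\avg{\|\omega U_t\|^2}=-\cE(\omega^2U_t,U_t)\le-\cE(\omega U_t,\omega U_t)+4m_0^2\avg{\|\omega U_t\|^2}\le-4m_0^2\avg{\|\omega U_t\|^2}.
\]
Since $\omega U_0=DG$ and $\|\omega^{-1}DF\|\le e^{-m_0d}\|DF\|$, the Cauchy--Schwarz inequality in \eqref{eq:HS} gives \eqref{eq:decay}.
\end{proof}

\section{The infinite volume limit}\label{sec:limit}

We compare the field in $\Lambda_L$ with the field on a torus by driving both with the same noise. The coupling uses Section \ref{sec:gap} only for the torus. For the other field, bounds that lose a factor $\log L$ are enough, and we begin with those.

\subsection{A priori bounds}

Let $\mu$ be the discretisation of $\mu_L$ for an arbitrary shape. Let $\phi_t$ solve \eqref{eq:sde} in equilibrium, and set $u(x)=\avg{\phi(x)}$ and $\Xi_t=\sqrt2\int_{t-1}^tP_{t-r}\,dB_r$.

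\begin{lemma}\label{lem:apriori}
For all $x\in\T$,
\begin{equation}\label{eq:apriori}
|u(x)|\le C\log L,\qquad\cov(\phi(x),\bar\phi)\le CL^{-2}\log L .
\end{equation}
In particular $\var\bar\phi\le CL^{-2}\log L$. Moreover, $\E|\phi_t(x)-\Xi_t(x)|\le C\log L$ for $x\in\Lambda$.
\end{lemma}

\begin{proof}
\emph{Lower bound on $u$.} Let $u_*=\avg{\phi\mid\bar\phi}$ and $b_*=\gamma\one_\Lambda\avg{V[\phi]\mid\bar\phi}$. Integration by parts in the directions orthogonal to $\one_\Lambda$ shows that $\Delta u_*-b_*$ is a multiple of $\one_\Lambda$. Integrating over $\T$ identifies the multiple:
\[
\Delta u_*=b_*-\rho_*\one_\Lambda,\qquad\rho_*=\gamma\avg{N\mid\bar\phi}/|\Lambda| .
\]
Since $u_*$ is harmonic off $\Lambda$, it attains its minimum at some $x\in\Lambda$, and there $b_*(x)\ge\rho_*$. By (Z2), the Brascamp--Lieb inequality and \eqref{eq:green}, we have $b_*(x)\le CL^{\beta/4\pi}e^{\gamma u_*(x)}$. Thus $\gamma\min u_*\ge\log\rho_*-C\log L$. By Jensen's inequality and (Z1), $\avg{\log\rho_*}\ge\avg{\log(\rho N/s)}\ge-C$. Therefore $u\ge-C\log L$. The same proof applies with $\rho/2$ in place of $\rho$.

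\emph{Concavity in $\rho$.} Solve \eqref{eq:sde} for the parameters $\rho_1$, $\rho_2$ and $(\rho_1+\rho_2)/2$, with the same noise and initial condition. As $V$ is convex, the average of the first two solutions is a subsolution of the third equation, and so lies below the third solution. Taking time averages shows that $u(x)=u_\rho(x)$ is concave in $\rho$. With $A=\max u$ we get
\begin{equation}\label{eq:concave}
|\Lambda|\cov(\phi(x),\bar\phi)=\partial_\rho u_\rho(x)\le\frac2\rho\big(u_\rho(x)-u_{\rho/2}(x)\big)\le C(A\vee\log L).
\end{equation}
Averaging over $x\in\Lambda$ bounds $\var\bar\phi$. Together with the Brascamp--Lieb inequality for $X$ and \eqref{eq:green}, this gives
\begin{equation}\label{eq:sd}
\var(P_1\phi(x))\le C(A\vee\log L),\qquad x\in\Lambda .
\end{equation}

\emph{Upper bound on $u$.} We assume $A\ge\log L$ and show that then $A\le C$. Let $b=\gamma\one_\Lambda\avg{V[\phi]}$ and $J=\int_0^1P_tb\,dt$. Integration by parts gives $\Delta u=b-\rho\one_\Lambda$, and hence
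\begin{equation}\label{eq:J}
J+P_1(A-u)\le A-u+\rho .
\end{equation}
The maximum of $u$ is attained at some $x_0\in\Lambda$. Since $\Lambda_L$ is convex or a torus, there is a square $Q'\subseteq\Lambda$ of side $3$ within distance $C$ of $x_0$. Let $Q$ be its central square of side $1$. By \eqref{eq:J} at $x_0$ and \eqref{eq:heat2},
\begin{equation}\label{eq:near-max}
\int_{Q'}(b+A-u)\le C .
\end{equation}
Duhamel's formula for \eqref{eq:v} reads
\[
v_1=P_1\phi_0-P_1Z_0+\int_0^1P_{1-t}\one_\Lambda(\rho-\gamma V[\phi_t])\,dt+\sqrt2\int_0^1P_{2-t}\,dB_t .
\]
The second and fourth terms have bounded variance. Since $\E v=u$, the bound \eqref{eq:sd} gives $\E|v-u|\le C\sqrt A+2J$ on $\Lambda$. By \eqref{eq:J} and \eqref{eq:near-max} it follows that
\begin{equation}\label{eq:v-near-A}
\int_{Q'}\E|v-A|\le C\sqrt A .
\end{equation}

Choose a convex $\Theta\in C^2(\R)$ with $\Theta'=-1$ on $(-\infty,0]$, $\Theta=0$ on $[A,\infty)$ and $\Theta''\le2/A$. Let $g=1+\Theta'(v)\in[0,1]$. Then $1-g\le2|v-A|/A$ and $g^2\le4v_+^2/A^2\le CA^{-2}e^{\gamma v}$. So \eqref{eq:v-near-A} and \eqref{eq:near-max} give
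\begin{equation}\label{eq:g1}
\E\int_Q(1-g)\le CA^{-1/2},\qquad\E\int_Qg^2V[Z]\le CA^{-2}.
\end{equation}
To bound $\nabla g$, note that It\^o's formula and stationarity give
\[
\E\big[\Theta'(v)(\Delta v+\rho-\gamma V[\phi])+\bar p\,\Theta''(v)\big]=0\qquad\text{on }\Lambda,
\]
whence $\E[\Theta'(v)\Delta v]\ge-b-C$. Also, $0\le\Theta''\le2/A$ implies
$\Theta(t')-\Theta(t)-\Theta'(t)(t'-t)\ge\frac A4(\Theta'(t')-\Theta'(t))^2$. Therefore
\[
\frac A4\,\epsilon^{-2}\sum_{x'\sim x}\E(g(x')-g(x))^2\le\Delta\E\Theta(v)(x)+b(x)+C,\qquad x\in\Lambda .
\]
We integrate against a cutoff $\chi\ge\one_Q$ with $\chi+|\Delta\chi|\le C\one_{Q'}$. Using $0\le\Theta(v)\le|v-A|$, \eqref{eq:near-max} and \eqref{eq:v-near-A}, we find
\begin{equation}\label{eq:g2}
\E\|\nabla g\|_Q^2\le CA^{-1/2}.
\end{equation}
On the event of Lemma \ref{lem:chaos}, inequality \eqref{eq:chaos} with $0$ in place of $v$ gives
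\[
1\le2\int_Q(1-g)+\|g\|_Q^2\le2\int_Q(1-g)+C\|\nabla g\|_Q^2+C\int_Qg^2V[Z].
\]
By \eqref{eq:g1} and \eqref{eq:g2} we conclude that $p_*\le CA^{-1/2}$, as claimed. Thus $A\le C\log L$ in all cases, and \eqref{eq:apriori} follows from \eqref{eq:concave}.

Finally, Duhamel's formula for \eqref{eq:sde} gives $\E|\phi_t(x)-\Xi_t(x)|\le\avg{|P_1\phi(x)|}+\rho+J(x)$. For $x\in\Lambda$ this is at most $C\log L$ by \eqref{eq:apriori}, \eqref{eq:sd} and \eqref{eq:J}.
\end{proof}

\subsection{Convergence with a free zero mode}

For real random variables let $\mathsf d(U,U')$ be the infimum of $\E[1\wedge|U-U'|]$ over all couplings. This is a complete metric for convergence in law.

\begin{lemma}\label{lem:coupling}
Let $\phi\sim\mu_L$ for a torus $\Lambda_L$, and let $\phi'\sim\mu_{L'}$ for a volume $\Lambda'_{L'}$ of any shape, where $L\le L'\le2L$. Let $R\ge2$ and identify a copy of $S_{3R}$ in $\Lambda_L$ with a copy in $\Lambda'_{L'}$. For every smooth $f$ supported in $S_{R/2}$,
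\begin{equation}\label{eq:coupling}
\mathsf d(\phi(f),\phi'(f))\le C(1+\|f\|_{L^1})R^{-1}\log L .
\end{equation}
If both volumes are tori, then $R^{-1}$ can be replaced by $e^{-cR}$.
\end{lemma}

\begin{proof}
It suffices to work on the lattice and to take $\|f\|_{L^1}\le1$. Start the two dynamics in equilibrium at time $-2R^2-1$, with noises that agree on $S_{3R}$. On $S_{2R}$ the difference $\delta=\phi'-\phi$ solves
\begin{equation}\label{eq:delta}
\partial_t\delta=\Delta\delta-\gamma V[\phi](e^{\gamma\delta}-1).
\end{equation}

Let $x\in S_{2R}$. By \eqref{eq:heat} and the strong Markov property, each of the two heat kernels started at $x$ exceeds the Dirichlet heat kernel of $S_{3R}$ by a non-negative function that is bounded by $C$ and has integral at most $1$. The Dirichlet parts of $\Xi_t(x)$ and $\Xi_t'(x)$ coincide, so $\E(\Xi_t(x)-\Xi_t'(x))^2\le C$. Lemma \ref{lem:apriori} now gives $\E|\delta|\le C\log L$ on $[-2R^2,0]\times S_{2R}$. Since $\partial_t|\delta|\le\Delta|\delta|$ by \eqref{eq:delta}, inequality \eqref{eq:mean-value} yields
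\begin{equation}\label{eq:K}
\E K\le C\log L,\qquad\text{where }K=\sup_{[-R^2,0]\times S_R}|\delta| .
\end{equation}

Next, both $w=\delta$ and $w=\gamma^{-1}(e^{-\gamma\delta}-1)$ satisfy
\begin{equation}\label{eq:subsolution}
\partial_tw\le\Delta w-\beta V[\phi]w,
\end{equation}
in which only the torus field $\phi$ appears. For the first function this follows from $e^t-1\ge t$. For the second, $\partial_tw=-e^{-\gamma\delta}\Delta\delta-\beta V[\phi]w$, and $-e^{-\gamma\delta}\Delta\delta\le\Delta w$ by convexity. Let $\tau$ be the minimum of $R$ and the time at which $Y$ reaches the inner boundary of $S_R$, and set
\[
\Sigma(x)=\mathsf E_x\Big[\exp\Big(-\beta\int_0^\tau V[\phi_{-r}](Y_r)\,dr\Big)\Big].
\]
By \eqref{eq:survival} and \eqref{eq:heat2} there is $c_1>0$ such that $\E\Sigma(x)\le Ce^{-2c_1R}$ for $x\in S_{R/2}$. The Feynman--Kac formula for \eqref{eq:subsolution} and the bound $-\delta\le\gamma^{-1}(e^{-\gamma\delta}-1)$ give
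\begin{equation}\label{eq:two-sided}
-\gamma^{-1}e^{\gamma K}\Sigma(x)\le\delta_0(x)\le K\Sigma(x).
\end{equation}
Hence $\E[1\wedge|\delta_0(f)|]\le\P(\gamma K>c_1R)+Ce^{-c_1R}$, and \eqref{eq:coupling} follows from \eqref{eq:K}.

If both volumes are tori, the upper bound in \eqref{eq:two-sided} also holds with the roles of the fields exchanged. So $|\delta_0|\le K(\Sigma+\Sigma')$, where $\Sigma'$ is defined from $\phi'$. Then $\E[1\wedge|\delta_0(f)|]\le\P(K>e^{c_1R})+Ce^{-c_1R}\le Ce^{-c_1R}\log L$.
\end{proof}

Write $\zeta_L=\avg{\bar\phi}_{\mu_L}$.

\begin{proposition}\label{prop:mu-limit}
There are a translation invariant probability measure $\mu_\infty$ on $S'(\R^2)$ and $\zeta\in\R$, with $\avg{\phi(f)}_{\mu_\infty}=\zeta\int f$, such that for every shape $\mu_L\to\mu_\infty$ in the sense of Theorem \ref{thm:main}(i) and $\zeta_L\to\zeta$. For tori, $|\zeta_L-\zeta|\le Ce^{-cL}$.
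\end{proposition}

\begin{proof}
Consider first tori, and apply Lemma \ref{lem:coupling} with $R=cL$ along dyadic scales. For each $f\in C_c^\infty(\R^2)$ the law of $\phi(f)$ converges, at an exponential rate in $\mathsf d$, to a limit that does not depend on the aspect ratio. By (L2) its moments converge. Joint laws and joint moments then converge by linearity in $f$.

By translation invariance $\avg{\phi(f)}_{\mu_L}=\zeta_L\int f$. For variables with bounded second moments $|\E U-\E U'|\le C\,\mathsf d(U,U')^{1/2}$, so $\zeta_L$ converges exponentially fast to some $\zeta$. By \eqref{eq:decay} the limiting second moment of $\phi(f)$ is at most $\zeta^2\|f\|_{L^1}^2+C\|f\|^2$. The limiting characteristic functional therefore extends continuously to $S(\R^2)$, and Minlos' theorem provides $\mu_\infty$.

Now let $\Lambda_L$ be planar, and let $\Lambda_L^\circ$ be the set of its points at distance at least $\sqrt L$ from the boundary. Lemma \ref{lem:coupling} with $R=\sqrt L/5$ shows that for any $x_L\in\Lambda_L^\circ$ the law of $\phi(f_{x_L})$ converges to that of $\phi(f)$ under $\mu_\infty$. By (L2) so do its moments. Taking $x_L=0$ gives $\mu_L\to\mu_\infty$. Next take $f\ge0$ with $\int f=1$. Then $\avg{\phi(f_x)}_{\mu_L}\to\zeta$ uniformly in $x\in\Lambda_L^\circ$. The function $\one_{\Lambda_L}-\int_{\Lambda_L^\circ}f_x\,dx$ has $L^1$ norm $O(L^{3/2})$, so by \eqref{eq:apriori} it contributes $O(L^{-1/2}\log L)$ to $\zeta_L$. Hence $\zeta_L\to\zeta$.
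\end{proof}

\subsection{Fixing the zero mode: proof of Theorem \ref{thm:main}}

It remains to show that conditioning $\bar\phi$ to equal its mean has little effect on local observables.

\begin{lemma}\label{lem:ensembles}
Let $\lambda_L=e^{\gamma\zeta_L}$ and $F=F_0(X(f))$, with $F_0$ bounded and $1$-Lipschitz. Then
\[
|\avg F_{\nu_{L,\lambda_L}}-\avg F_{\mu_L}|\le C\|f\|_{L^1}L^{-1}(\log L)^{3/2}.
\]
\end{lemma}

\begin{proof}
We work on the lattice. Let $q(z)=e^{sz-e^z}/\Gamma(s)$ be the density of $\log N$. Stirling's formula gives, for $s\ge1$,
\[
|q'(\log s+z)|\le Cs^{3/2}|e^z-1|e^{-s(e^z-1-z)}\le Cs .
\]
By (Z1), the conditional density of $\gamma\bar\phi$ given $X$, evaluated at $\gamma\zeta_L$, is $G=q(\gamma\zeta_L+\log M_L)$. By (Z2) and Bayes' formula,
\begin{equation}\label{eq:bayes}
\avg F_{\nu_{L,\lambda_L}}-\avg F=\cov(F,G)/\avg G .
\end{equation}
The denominator is the density of $\gamma\bar\phi$ at its mean. It is at least $cL/\sqrt{\log L}$ by (L3) and Lemma \ref{lem:apriori}.

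For the numerator, note that $X(f)=\phi(f)-\bar\phi\int f$ and $\log M_L=\log N-\gamma\bar\phi$, and that $N$ and $\bar\phi$ are increasing functions of $\phi$. So \eqref{eq:newman} applies with
\[
\tilde F=\phi(|f|)+\|f\|_{L^1}\bar\phi,\qquad\tilde G=Cs(\log N+\gamma\bar\phi).
\]
Since $\phi(x)-\gamma^{-1}\log N$ is a function of $X$, (Z1) gives $\cov(\phi(x),\log N)=\gamma^{-1}\var\log N\le C/s$. Together with \eqref{eq:apriori} and $s\le CL^2$ this yields $|\cov(F,G)|\le C\|f\|_{L^1}\log L$. The claim follows from \eqref{eq:bayes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and of Proposition \ref{prop:additional}(ii)]
Let $\lambda_0=e^{\gamma\zeta}$. We define $\nu_\lambda$ as the law of
\begin{equation}\label{eq:def-limit}
X=\phi\big((\lambda/\lambda_0)^{\alpha/2}\,\cdot\big)-\zeta,\qquad\phi\sim\mu_\infty .
\end{equation}

(i) Under $\mu_L$ we have $\bar\phi\to\zeta$ in probability, by Lemma \ref{lem:apriori} and Proposition \ref{prop:mu-limit}. Hence Proposition \ref{prop:mu-limit}, Lemma \ref{lem:ensembles} and (L2) show that $\nu_{L,\lambda_L}\to\nu_{\lambda_0}$ in the stated sense, where $\lambda_L\to\lambda_0$.

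Now let $\lambda>0$ be arbitrary. By \eqref{eq:scaling} and (Z1), $\lambda_L$ is continuous in $L$. So for large $L$ there is $L'$, tending to infinity with $L$, such that $\lambda_{L'}(L')^{2/\alpha}=\lambda L^{2/\alpha}$. Then $L'/L\to(\lambda/\lambda_0)^{\alpha/2}$. By \eqref{eq:scaling}, $\nu_{L,\lambda}$ is the law of $X((L'/L)\,\cdot)$ under $\nu_{L',\lambda_{L'}}$. Along any sequence $L'\to\infty$, the continuous seminorms $f\mapsto\avg{X(f)^2}^{1/2}_{\nu_{L',\lambda_{L'}}}$ are pointwise bounded. By the Banach--Steinhaus theorem they are equicontinuous on the test functions supported in any fixed compact set. We may therefore replace $L'/L$ by its limit, which proves (i).

(ii) Inequality \eqref{eq:decay} passes to the continuum limit and then to $\mu_\infty$, since laws and moments converge. Under the dilation \eqref{eq:def-limit} it becomes \eqref{eq:main} with $m=m_0(\lambda/\lambda_0)^{\alpha/2}$.

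(iii) The measure $\nu_\lambda$ is centred and translation invariant by Proposition \ref{prop:mu-limit}. Taking a disc in (i) shows that it is invariant under rotations and reflections. The nearest neighbour measures \eqref{eq:H} with $\Lambda=\T$ are reflection positive, and this property is preserved by the limits and by \eqref{eq:def-limit}. By (L1), \eqref{eq:main} and H\"older's inequality,
\[
|\avg{X(f_1)\cdots X(f_k)}_{\nu_\lambda}|\le(Ck/m)^k\,\|f_1\|\cdots\|f_k\|,
\]
which gives the growth condition of \cite{OS}. Clustering follows from \eqref{eq:main}. Moreover, by \eqref{eq:main} and the spectral theorem, the spectral measure of the Hamiltonian at the vector defined by a centred polynomial cylinder function is supported in $[m,\infty)$. Such vectors are dense in the orthogonal complement of the vacuum, which proves the statement on the spectrum.

A centred Gaussian measure satisfying \eqref{eq:main} would satisfy the bound in Proposition \ref{prop:additional}(ii). So it remains to disprove that bound, and by scaling we may take $\lambda=\lambda_0$. Let $0\le g\in C_c^\infty(\R^2)$. On the lattice torus, the change of variables $\phi\mapsto\phi-g$ gives
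\[
\avg{e^{\phi(\Delta g)}}=e^{\frac12\|\nabla g\|^2-\rho\int g}\,\big\langle e^{\int V[\phi](1-e^{-\gamma g})}\big\rangle\ge e^{\frac12\|\nabla g\|^2-\rho\int g}.
\]
The variable $\phi(\Delta g)=X(\Delta g)$ is centred, and uniformly sub-Gaussian by the Brascamp--Lieb inequality. Hence the lower bound passes to $\nu_{\lambda_0}$. If the bound in Proposition \ref{prop:additional}(ii) held, then replacing $g$ by $tg$ and letting $t\to\infty$ would give $\|\nabla g\|^2\le2C\|\Delta g\|^2$ for all such $g$. This fails for $g(\cdot/R)$ when $g\neq0$ and $R$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
By Theorem \ref{thm:main}(i), the distributions $g\mapsto\avg{X(f_x)X(g)}_{\nu_{L,\lambda}}$ converge pointwise. They therefore converge uniformly on the compact set of test functions $\{g_{x'}\colon|x-x'|=r\}$. Since $\nu_\lambda$ is centred, \eqref{eq:main} gives the claim.
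\end{proof}

\section{Asymptotics of the negative moments}\label{sec:tail}

\subsection{First order: proof of Theorem \ref{thm:tail}(i)}

For $s>0$ define
\[
\cK(s)=\log\int_\R e^{sz}\,\E[e^{-e^zM}]\,dz=\log\big(\Gamma(s)\E[M^{-s}]\big).
\]
Let $L$ be given by $s=\rho L^2/\gamma$. By \eqref{eq:scaling} and \eqref{eq:mu}, under $\mu_L$ the variable $\gamma\bar\phi+\frac2\alpha\log L$ has density $e^{sz-\cK(s)}\E[e^{-e^zM}]$. We set $\sigma=\rho\lambda_0^{-\alpha}/\gamma$ and $C_*=\sigma/\alpha$. Then
\begin{equation}\label{eq:K-prime}
\cK'(s)=\frac1\alpha\log\frac s\sigma+\gamma(\zeta_L-\zeta),\qquad\cK''(s)=\beta\var_{\mu_L}\bar\phi .
\end{equation}
By Proposition \ref{prop:mu-limit}, $\cK(s)=\frac s\alpha\log\frac s{e\sigma}+o(s)$. By (Z1) and Lemma \ref{lem:apriori}, $1/s\le\cK''(s)\le C$ for large $s$. Applying (L3) at the mean $\log t=\cK'(s)$, we obtain
\[
\log\E[e^{-tM}]=\cK(s)-s\cK'(s)+O(\log s)=-s/\alpha+o(s).
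\]
Every large $t$ arises in this way, and $s\sim\sigma t^\alpha$ by \eqref{eq:K-prime}. This proves the first statement in \eqref{eq:first-order}. By de Bruijn's Tauberian theorem \cite[Theorem 4.12.9]{BGT} it is equivalent to the second, with $c_*$ determined by $\inf_{r>0}(r+c_*r^{-\kappa})=C_*$. This gives $c_*=\sigma^{\kappa+1}/\kappa$.\qed

\subsection{The constant term: proof of Theorem \ref{thm:tail}(ii)}

On a torus the error term in \eqref{eq:K-prime} is $O(e^{-c\sqrt s})$. Integrating, we find a number $a(y)>0$ such that
\begin{equation}\label{eq:a}
\Gamma(s)\E[M^{-s}]=a(y)\sqrt{2\pi\beta y}\;\eta(iy)^2\Big(\frac s{e\sigma}\Big)^{s/\alpha}\big(1+O(e^{-c\sqrt s})\big).
\end{equation}
The tori with aspect ratios $y$ and $1/y$ are isometric, and $y\,\eta(iy)^4$ is invariant under $y\mapsto1/y$. Hence $a(y)=a(1/y)$. We now use the mass gap to identify $a(y)$.

\begin{lemma}\label{lem:a}
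For all $y>0$ we have $a(y)=1$.
\end{lemma}

\begin{proof}
Let $\det'$ be the product of the non-zero eigenvalues of the graph Laplacian on the $n_1\times n_2$ discrete torus. As $n_1,n_2\to\infty$ with $n_2/n_1\to y$,
\begin{equation}\label{eq:det}
{\det}'\sim n_1n_2\,e^{4\mathsf Gn_1n_2/\pi}\,y\,\eta(iy)^4,
\end{equation}
where $\mathsf G$ is Catalan's constant \cite{DD,CJK}. Let the discretisation of $\Lambda_L$ have sides $L_i=\epsilon n_i$. For $k\in\{1,2,4\}$ let $\cZ_k=\int e^{-H}\prod_x\frac{d\phi(x)}{\sqrt{2\pi}}$ on the torus with sides $L_1$ and $kL_2$. Separating the zero mode gives
\[
\cZ_1=\Big(\frac{n_1n_2}{2\pi\det'}\Big)^{1/2}\gamma^{-1}\,\Gamma(s)\,\E[M_L^{-s}].
\]
By Lemma \ref{lem:approx}, \eqref{eq:det}, \eqref{eq:scaling} and \eqref{eq:a}, as $L\to\infty$,
\[
\lim_{\epsilon\to0}e^{2\mathsf Gn_1n_2/\pi}\cZ_1=(a(y)+o(1))\Big(\frac{\rho}{\gamma e\sigma}\Big)^{\rho L^2/(\gamma\alpha)}.
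\]
The same holds for $\cZ_k$, with $kn_2$, $ky$ and $kL^2$ in place of $n_2$, $y$ and $L^2$. The factors exponential in the volume cancel in the ratios $\cZ_k^2/\cZ_{2k}$, so
\begin{equation}\label{eq:ratio}
\lim_{L\to\infty}\lim_{\epsilon\to0}\frac{\cZ_k^2}{\cZ_{2k}}=\frac{a(ky)^2}{a(2ky)},\qquad k=1,2 .
\end{equation}

On the other hand, $\cZ_k=\operatorname{Tr}\mathsf T^{kn_2}$. Here $\mathsf T$ is the operator on $L^2(\R^{n_1})$ with kernel
\[
(2\pi)^{-n_1/2}e^{-H_0(\varphi)/2}\,e^{-|\varphi-\varphi'|^2/2}\,e^{-H_0(\varphi')/2},
\]
and $H_0$ collects the terms of $H$ belonging to one row. This operator is positive semidefinite and of trace class, and its kernel is strictly positive. So its eigenvalues satisfy $t_0>t_1\ge t_2\ge\dots\ge0$, and the corresponding orthonormal eigenfunctions $\Omega_j$ can be chosen with $\Omega_0>0$.

Take $F\in C_c^\infty(\R^{n_1})$ with $\int F\Omega_0\Omega_1\ne0$, and evaluate it on two rows at distance $j\epsilon$. As the second side of the torus tends to infinity, the covariance of these two variables converges to a limit that is at least $(t_1/t_0)^j(\int F\Omega_0\Omega_1)^2$. Since \eqref{eq:decay} is uniform in the side lengths and $j$ is arbitrary, $t_1/t_0\le e^{-m_0\epsilon}$.

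Let $r_k=\sum_j(t_j/t_0)^{kn_2}$, so that $\cZ_k^2/\cZ_{2k}=r_k^2/r_{2k}$. Since $r_2\le r_1$, we have $r_1\le r_1^2/r_2$. Thus $r_1$ stays bounded in the double limit \eqref{eq:ratio}. Moreover,
\[
1\le r_4\le r_2\le1+e^{-m_0L_2}r_1 .
\]
Hence $r_2^2/r_4\to1$, that is, $a(4y)=a(2y)^2$. As $y$ is arbitrary, $a(2y)=a(y)^2$ for all $y$. Combining this with the symmetry of $a$ gives
\[
a(y)=a(1/y)=a(1/(2y))^2=a(2y)^2=a(y)^4,
\]
and so $a(y)=1$.
\end{proof}

This proves \eqref{eq:moments}. To invert it we use a local central limit theorem.

\begin{lemma}\label{lem:inversion}
Let $w\colon\R\to[0,\infty)$ be log-concave. Suppose that $\int e^{sz}w(z)\,dz\sim As^b(s/e\tau)^{s/\theta}$ as $s\to\infty$, for some $A,\tau,\theta>0$ and $b\in\R$. Then, as $z\to\infty$ and with $s=\tau e^{\theta z}$,
\[
w(z)\sim As^b\sqrt{\theta s/2\pi}\;e^{-s/\theta}.
\]
\end{lemma}

\begin{proof}
Let $U$ have density proportional to $e^{sz'}w(z')$, and let $\tilde U=\sqrt{\theta s}\,(U-z)$. For fixed $\xi\in\R$ and $h=\xi\sqrt{\theta s}$, the hypothesis gives
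\[
\log\E e^{\xi\tilde U}=\frac{s+h}\theta\log\Big(1+\frac hs\Big)-\frac h\theta+o(1)\longrightarrow\frac{\xi^2}2 .
\]
So $\tilde U$ converges in law to a standard Gaussian. By (L2) its density at $0$ tends to $(2\pi)^{-1/2}$. Since $e^{sz}=(s/\tau)^{s/\theta}$, this is the claim.
\end{proof}

\begin{proof}[Proof of \eqref{eq:laplace} and \eqref{eq:small-ball}]
The functions $z\mapsto\E[e^{-e^zM}]$ and $z\mapsto\P(M\le e^{-z})$ are log-concave. On the lattice this follows from Pr\'ekopa's theorem and the convexity of $\log M_L$, and it is preserved by the continuum limit and by \eqref{eq:scaling}. Let $A_y=\sqrt{2\pi\beta y}\,\eta(iy)^2$. By \eqref{eq:moments}, Lemma \ref{lem:inversion} applies to the first function with $(A,b,\tau,\theta)=(A_y,0,\sigma,\alpha)$. This gives \eqref{eq:laplace}.

For the second function, \eqref{eq:moments}, Stirling's formula and $1/\alpha=1+1/\kappa$ give
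\[
\int_\R e^{sz}\,\P(M\le e^{-z})\,dz=\frac{\E[M^{-s}]}s\sim\frac{A_y}{\sqrt{2\pi s}}\Big(\frac s{e\sigma^{\kappa+1}}\Big)^{s/\kappa}.
\]
Lemma \ref{lem:inversion} yields $\P(M\le r)\sim\frac{A_y\sqrt\kappa}{2\pi}e^{-c_*r^{-\kappa}}$. Since $\beta\kappa=8\pi$, the prefactor equals $2\sqrt y\,\eta(iy)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:additional}(i)]
For $w(z)=\E[e^{-e^zM}]$ on a torus, the proof of Lemma \ref{lem:inversion} and (L2) show that $\cK''(s)\sim1/(\alpha s)$. By translation invariance and \eqref{eq:K-prime},
\[
\int_{\Lambda_L}\cov_{\mu_L}(\phi(f),\phi(f_x))\,dx=L^2\var_{\mu_L}\bar\phi\longrightarrow\frac\gamma{\alpha\beta\rho}=\frac1{\alpha^2\beta C_*\lambda_0^\alpha}.
\]
By \eqref{eq:decay} we may pass to the limit under the integral. This proves the claim for $\lambda=\lambda_0$, and the general case follows from \eqref{eq:def-limit}.
\end{proof}

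\end{document}
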